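\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\K}{\operatorname{K}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HP}{\operatorname{HP}}
\newcommand{\Hom}{\operatorname{Hom}}
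\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title{Rational structures on periodic cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By using refined topological cyclic homology at all primes simultaneously, we show that the periodic cyclic homology of smooth and proper complex dg categories has a functorial rational structure over $\Q(i)$. It is unique up to natural isomorphism, and every finite diagram of functors preserves a lattice in it. For real dg categories the structure is defined over $\Q$. No geometric realization is assumed. This gives a non-canonical version of the rational structure conjectured by Katzarkov--Kontsevich--Pantev.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}
The cyclotomic trace
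\[
\K(A)\to\TC(A)
\]
of B\"okstedt--Hsiang--Madsen \cite{BHM} was designed for connective ring spectra, and Schlichtkrull \cite[Section 1.3]{Sch} asked what should replace it for non-connective ones. A central class of such rings is formed by the smooth and proper dg algebras, which play the role of smooth projective varieties in noncommutative geometry. For these, the refined topological cyclic homology of Efimov and Scholze provides an analogue of $p$-adic \'etale cohomology, one prime at a time; see \cite{E}, \cite{M2}. What is missing is an analogue of singular cohomology, that is, a single rational theory underlying all the others. In this paper we show that such a theory exists, although not that there is a preferred choice of it. We first describe the problem in more detail.

\subsection{The lattice conjecture}\label{latticesection}
Let $k$ be a field of characteristic zero. We write $\cS_k$ for the category whose objects are the categories $\cC=\Perf(A)$ of perfect modules over smooth and proper dg $k$-algebras, and whose morphisms are the isomorphism classes of exact $k$-linear functors (equivalently, of perfect bimodules). The Hochschild complex $\HH(\cC/k)$ has an action of the circle group $\mathbb T$, and the periodic cyclic homology groups
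\[
\HP_n(\cC/k)=\pi_n\HH(\cC/k)^{t\mathbb T}
\]
are finite dimensional $k$-vector spaces depending only on the parity of $n$. For the category of perfect complexes on a smooth projective variety they are the even and odd de Rham cohomology.

When $k=\C$, de Rham cohomology contains singular cohomology as a functorial rational structure. Katzarkov--Kontsevich--Pantev \cite{KKP} conjectured that $\HP_n$ has a natural rational structure on all of $\cS_\C$. Blanc \cite{B} constructed a candidate, the topological K-theory $\K^{\mathrm{top}}_n(\cC)$, and his \emph{lattice conjecture} asserts that the Chern character
\begin{equation}\label{Blancmap}
\K^{\mathrm{top}}_n(\cC)\otimes\C\to\HP_n(\cC/\C)
\end{equation}
is an isomorphism. This is known for varieties and their admissible subcategories \cite{B}, \cite{Pe}, for many quotient stacks \cite{HLP}, and for proper connective dg algebras \cite{K}. Each of these results starts from a description of $\cC$ in terms of commutative geometry or of ordinary algebras.

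Much less is known without such a description. If $\Phi$ is an endofunctor of $\cC$, then the difference of its traces on $\HP_0$ and $\HP_1$ is an integer by the Lefschetz formula of Lunts \cite{L} and Polishchuk \cite{Po}. The rationality of each trace separately would follow from the lattice conjecture, or from the sign conjecture of Marcolli--Tabuada \cite{MT}, but we know of no unconditional proof in the literature.

\subsection{The rational structure}
Let $H$ be a functor with values in finite dimensional $k$-vector spaces and let $E$ be a subfield of $k$. By an \emph{$E$-form} of $H$ we understand a subfunctor $L\subseteq H$ of $E$-vector spaces such that $L\otimes_Ek\to H$ is an isomorphism. A \emph{finite diagram} is a diagram indexed by a quiver with finitely many vertices and arrows; loops and cycles are allowed. A \emph{lattice} in a finite diagram of vector spaces over a number field $E$ is a family of finitely generated $\cO_E$-submodules which span the vector spaces and are preserved by the arrows.

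\begin{maintheorem}\label{formtheorem}
Let $n$ be an integer.
\begin{enumerate}
\item[(i)] The functor $\HP_n(-/\C)$ on $\cS_\C$ has an $E$-form for every number field $E\subset\C$ without real embeddings. In particular, it has a $\Q(i)$-form.
\item[(ii)] The functor $\HP_n(-/\R)$ on $\cS_\R$ has a $\Q$-form.
\item[(iii)] The sum of two copies of $\HP_n(-/\C)$ has a $\Q$-form. A single copy has a $\Q$-form if and only if it has an $\R$-form.
\end{enumerate}
In each case the form is unique up to natural isomorphism, and its restriction to any finite diagram contains a lattice.
\end{maintheorem}

The uniqueness implies that the form in (i) is isomorphic to topological K-theory with coefficients in $E$ wherever the lattice conjecture holds, and that it satisfies a K\"unneth formula; see Corollary~\ref{propertiescorollary}. For a single endofunctor we get the following analogue of the integrality theorem of Katz--Messing \cite{KM}.

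\begin{maintheorem}\label{polynomialtheorem}
Let $\cC$ be a smooth and proper dg category over a field $k$ of characteristic zero and let $\Phi$ be an exact $k$-linear endofunctor of $\cC$. Then the characteristic polynomials of $\Phi$ on $\HP_0(\cC/k)$ and on $\HP_1(\cC/k)$ both belong to $\Z[t]$.
\end{maintheorem}

The homotopy theoretic input is a recent theorem of Matsumoto \cite{M2}, stated below as Theorem~\ref{Matsumototheorem}. It shows that over a finite extension of $\Q_p$, periodic cyclic homology is isomorphic, after extension of scalars, to refined topological cyclic homology, which is a finitely generated $\Z_p$-module. This is a local statement, and it supplies no maps between the realizations at different primes. We assemble these realizations in three steps.

A finite diagram in $\cS_\C$ is defined over a finitely generated field $F$, so that Matsumoto's theorem can be applied along \emph{every} embedding of $F$ into every $\overline{\Q}_p$. In the first step we deduce from this that the isomorphism class of the resulting diagram $H$ of periodic cyclic homology groups is a rational point of the relevant moduli problem. It follows that a multiple $H^{\oplus d}$ is defined over $\Q$. In the second step we divide by $d$. The obstructions are Brauer classes over number fields, and the $p$-adic realizations show that they vanish at all finite places. Finally, a compactness argument takes us from finite diagrams to the whole category.

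\begin{example}\label{Serreexample}
Serre's supersingular elliptic curves show that no prime can be left out in the second step. Let $X$ be such a curve over $\overline{\mathbb F}_p$ with $p\equiv 1\bmod 4$. The analogue of $\HP_1$ is $\TP_1(X)[1/p]$, the first crystalline cohomology group. This is two dimensional, and the endomorphisms of $X$ generate an action of the quaternion algebra $D$ ramified at $p$ and $\infty$. Since $p$ splits in $\Q(i)$, the algebra $D\otimes\Q(i)$ is a division algebra and has no two dimensional module over $\Q(i)$. Thus the analogue of Theorem~\ref{formtheorem}(i) fails in characteristic $p$, even though the obstruction vanishes at all places not above $p$.
\end{example}

\subsection{Limitations and related work}
Theorem~\ref{formtheorem} falls short of the lattice conjecture. The form is unique as an abstract functor, but its embedding in $\HP_n$ is determined only up to a natural automorphism of $\HP_n$. We do not prove that (\ref{Blancmap}) is injective or surjective. The K\"unneth isomorphisms that we obtain are natural, but we do not claim that they are associative or that they agree with those of $\HP_*$. For complex categories we also leave open whether $\Q(i)$ can be replaced by $\Q$. By part (iii), what remains of this question is purely archimedean, and Example~\ref{icosahedralexample} shows that our argument cannot decide it.

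The $p$-adic theory on which we rely goes back to Efimov's rigidity theorem \cite{E}, to Scholze's work on refined topological cyclic homology, and to Matsumoto's treatment \cite{M1} of the case of good reduction. We need the full strength of the preprint \cite{M2}, because the primes of bad reduction must be included. The idea of proving that a number is rational by examining it at all primes is familiar from Zalesskii's theorem on the traces of idempotents \cite{Z}. The use of local indices to find fields of definition is classical in the representation theory of finite groups, and it amounts to running Serre's argument in Example~\ref{Serreexample} backwards.

\subsection*{Organization of the paper}
Section~\ref{formsection} collects what we need about forms of diagrams, including a Hasse principle for multiplicities and the compactness argument. In Section~\ref{descentsection} we show that a finite diagram which is $p$-adically rational at every embedding descends to a number field. Refined topological cyclic homology enters in Section~\ref{HPsection}, where we prove Theorems~\ref{formtheorem} and~\ref{polynomialtheorem} and derive some consequences.

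\section{Forms of diagrams}\label{formsection}
This section is purely algebraic. All fields have characteristic zero, and a \emph{diagram over $k$} is a functor from a small category to the category of finite dimensional $k$-vector spaces. We view a finite diagram as a functor on the free category generated by its quiver. Given a set $A$ of objects, $H|_A$ denotes the restriction of $H$ to the full subcategory on $A$.

\subsection{Extension of scalars}
Suppose that the index category has finitely many objects. Then the endomorphisms of a diagram form a finite dimensional algebra and the Krull--Schmidt theorem applies. In particular, $H^{\oplus d}\cong H'^{\oplus d}$ implies $H\cong H'$ for $d\geq1$. The following lemma is the Noether--Deuring theorem.

\begin{lemma}\label{NDlemma}
Let $L$ and $L'$ be diagrams over $E$, indexed by a category with finitely many objects, and let $k$ be an extension of $E$. Then
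\[
\Hom(L,L')\otimes_Ek=\Hom(L\otimes_Ek,L'\otimes_Ek).
\]
If $L\otimes_Ek$ and $L'\otimes_Ek$ are isomorphic, then so are $L$ and $L'$.
\end{lemma}
\begin{proof}
The morphisms are the solutions of a system of linear equations over $E$ in finitely many unknowns, which gives the first statement. The product of the determinants of the components is a polynomial function on $\Hom(L,L')$. If it is non-zero at a point with coordinates in $k$, then it is non-zero at a point with coordinates in the infinite field $E$.
\end{proof}

\begin{lemma}\label{unitlemma}
Let $f\co\Gamma\to\Gamma'$ be a homomorphism of finite dimensional algebras. A unit of $\Gamma'$ which lies in the image of $f$ is the image of a unit of $\Gamma$.
\end{lemma}
\begin{proof}
The inverse of a unit of $\Gamma'$ is a polynomial in that unit, so we may assume that $f$ is surjective. Then $f$ maps the radical onto the radical, and the induced surjection of semisimple algebras is the projection onto a direct factor. A unit therefore lifts to an element which is a unit modulo the radical, and such an element is a unit.
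\end{proof}

\subsection{A Hasse principle for multiplicities}
We say that a diagram is \emph{divisible by $d$} if it is isomorphic to $L^{\oplus d}$ for some diagram $L$ over the same field.

\begin{proposition}\label{Hasseproposition}
Let $U$ be a finite diagram over a number field $E$. If $U\otimes_EE_v$ is divisible by $d$ for every place $v$ of $E$, then $U$ is divisible by $d$.
\end{proposition}
\begin{proof}
Write $U=\bigoplus_jU_j^{\oplus m_j}$, where the $U_j$ are indecomposable and pairwise non-isomorphic. The quotient of $\End(U)$ by its radical is
\[
\bar\Gamma=\prod_jM_{m_j}(D_j),
\]
where $D_j$ is a division algebra. Thus the multiplicities $m_j$ are the sizes of the matrix algebras in $\bar\Gamma$, and $U$ is divisible by $d$ if and only if $d$ divides each of them.

Let $Z_j$ be the center of $D_j$ and $s_j$ its index. For a place $w$ of $Z_j$, let $s_{j,w}$ be the local index, so that $D_j\otimes_{Z_j}Z_{j,w}$ is a matrix algebra of size $s_j/s_{j,w}$ over a division algebra $D_{j,w}$. In characteristic zero the radical commutes with extension of scalars. By Lemma~\ref{NDlemma}, the quotient of $\End(U\otimes_EE_v)$ by its radical is therefore
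\[
\bar\Gamma\otimes_EE_v=\prod_j\prod_{w\mid v}M_{m_js_j/s_{j,w}}(D_{j,w}).
\]
Hence the assumption says that $d$ divides $m_js_j/s_{j,w}$ for all $j$ and all places $w$ of $Z_j$. By the Albert--Brauer--Hasse--Noether theorem and the equality of index and exponent over number fields \cite[Section 32]{R}, $s_j$ is the least common multiple of the $s_{j,w}$. For fixed $j$, the integers $s_j/s_{j,w}$ consequently have no common prime factor, and $d$ divides $m_j$.
\end{proof}

\subsection{Infinite diagrams}
We now allow an arbitrary small index category. Let $H$ be a diagram, let $X$ be an object, and let $A\subseteq B$ be finite sets of objects with $X\in B$. Consider the automorphisms of $H|_B$ that restrict to the identity on $A$, and let
\[
N_{A,B}\subseteq\GL(H(X))
\]
be the group formed by their components at $X$. We order the pairs $(A,B)$ by inclusion in each variable.

\begin{lemma}\label{stablelemma}
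Along any directed set of pairs $(A,B)$, the groups $N_{A,B}$ decrease and are eventually constant.
\end{lemma}
\begin{proof}
Let $J_{A,B}\subseteq\End(H(X))$ be the space of components at $X$ of the endomorphisms of $H|_B$ that vanish on $A$. Applying Lemma~\ref{unitlemma} to the restriction homomorphism
\[
\End(H|_B)\to\End(H|_A)\times\End(H(X))
\]
and to units of the form $(1,1+x)$, we find that
\[
N_{A,B}=(1+J_{A,B})\cap\GL(H(X)).
\]
The $J_{A,B}$ form a decreasing family of subspaces of a finite dimensional vector space, so they are eventually constant.
\end{proof}

\begin{proposition}\label{compactnessproposition}
Let $H$ be a diagram over $k$ and let $E$ be a subfield of $k$.
\begin{enumerate}
\item[(i)] If $H|_A$ has an $E$-form for every finite set $A$ of objects, then $H$ has an $E$-form.
\item[(ii)] Any two $E$-forms of $H$ are isomorphic as diagrams over $E$.
\end{enumerate}
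\end{proposition}
\begin{proof}
(i) Given a set $S$ of objects, call an $E$-form $L$ of $H|_S$ \emph{admissible} if, for all finite sets $A\subseteq B$ with $A\subseteq S$, the form $L|_A$ extends to an $E$-form of $H|_B$. The empty form is admissible by assumption, and the union of a chain of admissible forms is admissible. By Zorn's lemma, it suffices to extend an admissible form $L$ on $S$ to an admissible form on $S\cup\{X\}$, where $X\notin S$.

Consider the directed set of pairs of finite sets $(A,B)$ with $A\subseteq S$ and $A\cup\{X\}\subseteq B$. Let $Y_{A,B}$ be the set of subspaces $L'(X)\subseteq H(X)$, where $L'$ runs through the $E$-forms of $H|_B$ that extend $L|_A$. These sets are non-empty and decrease as $(A,B)$ grows. We claim that $Y_{A,B}$ is a single orbit of $N_{A,B}$.

It is clearly preserved by this group. Let $L'$ and $L''$ be two extensions of $L|_A$ to $B$. They are isomorphic by Lemma~\ref{NDlemma}, hence $L''=gL'$ for an automorphism $g$ of $H|_B$. Let $\Gamma$ be the image of $\End(L')$ in $\End(L|_A)$. Since $\End(H|_B)=\End(L')\otimes_Ek$, the restriction $g|_A$ lies in $\Gamma\otimes_Ek$. It also maps $L|_A$ onto itself, so it is a unit of $\End(L|_A)$ which lies in
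\[
(\Gamma\otimes_Ek)\cap\End(L|_A)=\Gamma.
\]
By Lemma~\ref{unitlemma} it is the restriction of an automorphism $h$ of $L'$. Then $gh^{-1}$ is the identity on $A$ and takes $L'$ to $L''$, which proves the claim.

By Lemma~\ref{stablelemma}, the $Y_{A,B}$ are eventually orbits of one and the same group. Being nested, they are eventually equal, so they have a common element $L(X)$. The extended family is an $E$-form on $S\cup\{X\}$, because each morphism involves at most two objects, and it is admissible by construction.

(ii) Let $L$ and $L'$ be $E$-forms of $H$. Call an isomorphism $f\co L|_S\to L'|_S$ admissible if $f|_A$ extends to an isomorphism $L|_B\to L'|_B$ for all finite sets $A\subseteq B$ with $A\subseteq S$. The empty isomorphism is admissible by Lemma~\ref{NDlemma}. For $X\notin S$ and $(A,B)$ as above, the components at $X$ of the extensions of $f|_A$ form a coset of the group $N_{A,B}$ associated with the diagram $L$. As before, these cosets are nested and eventually equal, and a common element extends $f$ admissibly to $X$. Zorn's lemma finishes the proof.
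\end{proof}

\section{Descent from the $p$-adic places}\label{descentsection}
In this section we isolate the property of periodic cyclic homology that we shall use, and we show that it forces a finite diagram to be defined over a number field.

\subsection{$p$-adically rational diagrams}
Let $F$ be a finitely generated extension of $\Q$. It can be embedded in $\overline{\Q}_p$ for every prime $p$. Given an embedding $\iota\co F\to\overline{\Q}_p$, we write $K_\iota$ for the finite extension of $\Q_p$ generated by its image.

\begin{definition}\label{rationaldefinition}
A finite diagram $H$ over $\C$ is \emph{$p$-adically rational at all embeddings} if it has a form $H_F$ over a finitely generated subfield $F\subset\C$ with the following property. For every prime $p$ and every embedding $\iota\co F\to\overline{\Q}_p$ there is a diagram $T_\iota$ of finitely generated $\Z_p$-modules such that
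\begin{equation}\label{localiso}
T_\iota\otimes_{\Z_p}K_\iota\cong H_F\otimes_{F,\iota}K_\iota.
\end{equation}
\end{definition}

No compatibility between the various $T_\iota$ is required. If $H$ has this property, then so does $H\oplus H$.

\begin{lemma}\label{embeddinglemma}
Let $F$ be a finitely generated extension of $\Q$ and let $a\in F$. If $\iota(a)\in\Q_p$ for all $p$ and all embeddings $\iota\co F\to\overline{\Q}_p$, then $a\in\Q$.
\end{lemma}
\begin{proof}
Since $\overline{\Q}_p$ is algebraically closed and has infinite transcendence degree, every embedding of $\Q(a)$ extends to $F$. If $a$ is transcendental, choose a transcendental element $x\in\Q_p$ and send $a$ to $x\sqrt p\notin\Q_p$. If $a$ is algebraic but not rational, choose a prime $p$ which ramifies in $\Q(a)$. An embedding that induces a ramified place does not take $a$ into $\Q_p$.
\end{proof}

\subsection{The field of moduli}
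Fix a finite quiver and the dimensions $r_X$ of the vector spaces at its vertices. Let $R$ be the affine space of tuples of matrices of the corresponding sizes, one matrix for each arrow. The group $G=\prod_X\GL_{r_X}$ acts on $R$ by change of basis. A diagram $H$ over a field $k$ determines, after a choice of bases, a point of $R(k)$ and thereby an orbit map $G_k\to R_k$. We write
\[
I(H)=\ker(k[R]\to k[G])
\]
for the kernel of the induced homomorphism of coordinate rings. This ideal depends only on the isomorphism class of $H$, and its formation commutes with extension of $k$.

If $k$ is algebraically closed, then $I(H)$ is the ideal of the closure of the orbit of $H$, and the orbit is open and dense in its closure. Two orbits with the same closure must intersect, so in this case $I(H)$ determines $H$ up to isomorphism.

\begin{proposition}\label{moduliproposition}
Let $H$ be $p$-adically rational at all embeddings. Then there are an integer $d\geq1$ and a diagram $U$ over $\Q$ such that
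\[
U\otimes\C\cong H^{\oplus d}\qquad\text{and}\qquad U\otimes\Q_p\cong T_\iota[1/p]^{\oplus d}
\]
for every $p$ and every $\iota\co F\to\overline{\Q}_p$.
\end{proposition}
\begin{proof}
Fix a monomial order. The reduced Gr\"obner basis of an ideal is unique and is unchanged by extension of the ground field. Let $a\in F$ be one of the coefficients in the reduced Gr\"obner basis of $I(H_F)$. By (\ref{localiso}), the image of this basis under $\iota$ is the reduced Gr\"obner basis of $I(T_\iota[1/p])$, so that $\iota(a)\in\Q_p$. This holds for all $p$ and $\iota$, hence $a\in\Q$ by Lemma~\ref{embeddinglemma}.

It follows that the closure of the orbit of $H$ is defined over $\Q$. Its points with coordinates in $\overline{\Q}$ are Zariski dense, so one of them lies in the orbit itself. Thus $H\cong W\otimes_{\overline{\Q}}\C$ for a diagram $W$ over $\overline{\Q}$. The ideal $I(W)$ is generated by polynomials with rational coefficients. For every automorphism $\sigma$ of $\overline{\Q}$ we therefore have $I(W^\sigma)=I(W)$, and consequently $W^\sigma\cong W$.

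Choose a form of $W$ over a number field $N$, and let $U$ be this form regarded as a diagram over $\Q$. Then $U\otimes\overline{\Q}$ is a sum of $d=[N:\Q]$ conjugates of $W$, which gives $U\otimes\C\cong H^{\oplus d}$. By Lemma~\ref{NDlemma} we have $U\otimes F\cong H_F^{\oplus d}$. Extending scalars along $\iota$ and using (\ref{localiso}), we see that $U\otimes\Q_p$ and $T_\iota[1/p]^{\oplus d}$ become isomorphic over $K_\iota$. They are then isomorphic, again by Lemma~\ref{NDlemma}.
\end{proof}

\subsection{Forms and lattices}
We can now combine this with the Hasse principle.

\begin{theorem}\label{finitetheorem}
Let $H$ be a finite diagram over $\C$ which is $p$-adically rational at all embeddings.
\begin{enumerate}
\item[(i)] $H$ has an $E$-form for every number field $E\subset\C$ without real embeddings.
\item[(ii)] If $H$ has an $\R$-form, then it has a $\Q$-form.
\item[(iii)] $H\oplus H$ has a $\Q$-form.
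\item[(iv)] Let $L$ be a form of $H$ over any number field $E\subset\C$. Then
\[
L\otimes_EE_v\cong T_\iota\otimes_{\Z_p}E_v
\]
for every place $v$ above $p$ and every $\iota\co F\to\overline{\Q}_p$, and $L$ contains a lattice.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $U$ and $d$ be as in Proposition~\ref{moduliproposition} and let $E\subset\C$ be a number field. If $v$ is a finite place of $E$, then $U\otimes E_v$ is divisible by $d$ because $U\otimes\Q_p$ is. The same holds at a complex place because $U\otimes\C\cong H^{\oplus d}$. In (i) there are no other places. In (ii) we take $E=\Q$; if $H_\R$ is a real form, then $U\otimes\R\cong H_\R^{\oplus d}$ by Lemma~\ref{NDlemma}, which takes care of the real place. In both cases Proposition~\ref{Hasseproposition} gives $U\otimes E\cong L^{\oplus d}$ for some $L$, and $L\otimes_E\C\cong H$ by the Krull--Schmidt theorem.

For (iii), let $\bar H$ be the complex conjugate diagram. Since $H^{\oplus d}$ is defined over $\Q$, we have $\bar H^{\oplus d}\cong H^{\oplus d}$, and hence $\bar H\cong H$. The real diagram underlying $H$ has complexification $H\oplus\bar H\cong H\oplus H$, so (ii) applies to $H\oplus H$.

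In (iv) we have $L^{\oplus d}\cong U\otimes E$ by Lemma~\ref{NDlemma}, so the stated isomorphism follows from Proposition~\ref{moduliproposition} and the Krull--Schmidt theorem. The image of $T_\iota\otimes\cO_{E_v}$ under this isomorphism is a family of $\cO_{E_v}$-lattices in $L\otimes_EE_v$ which is preserved by the arrows. Now choose an arbitrary $\cO_E$-lattice in each of the vector spaces $L(X)$. As there are only finitely many arrows, the completions of these lattices are preserved at all but finitely many places $v$. At the remaining places we replace the completions by the local lattices just constructed. The $\cO_E$-lattices with these modified completions are preserved by the arrows.
\end{proof}

\begin{example}\label{icosahedralexample}
The assumption in (ii) cannot be omitted. The binary icosahedral group has two irreducible complex representations of dimension two. They correspond to a single simple factor of the rational group algebra, namely the quaternion algebra over $\Q(\sqrt5)$ which is ramified exactly at the two real places. Their sum is defined over every $\Q_p$ and so satisfies Definition~\ref{rationaldefinition}, but it has no real form.
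\end{example}

\section{The rational structure on periodic cyclic homology}\label{HPsection}
We now verify that the results of the previous section apply to periodic cyclic homology, and we prove the theorems stated in the introduction.

\subsection{Refined topological cyclic homology}
Let $K$ be a finite extension of $\Q_p$ and let $C$ be the completion of an algebraic closure of $K$. For $\cC$ in $\cS_K$ we put
\[
T_n(\cC)=\pi_nL_{K(1)}\TC^{\mathrm{ref}}(\cC_C;\Z_p),
\]
where $\TC^{\mathrm{ref}}$ is the refinement of topological cyclic homology defined by means of the rigidity of the category of localizing motives \cite{E}, \cite{M2}. Its construction will not be needed. We only use the following result, in which $B_{\dR}$ is Fontaine's field of $p$-adic periods.

\begin{theorem}[Matsumoto \cite{M2}]\label{Matsumototheorem}
For every smooth and proper $K$-linear category $\cC$, the $\Z_p$-module $T_n(\cC)$ is finitely generated, and there is an isomorphism
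\[
T_n(\cC)\otimes_{\Z_p}B_{\dR}\cong\HP_n(\cC/K)\otimes_KB_{\dR}
\]
which is natural with respect to exact $K$-linear functors.
\end{theorem}

The comparison isomorphism is \cite[Theorem 1.2]{M2}. For the finite generation see Theorem~3.18 and Lemma~3.26 of that paper, as summarized in its Section~1.4. It is important for us that $\cC$ is not assumed to have good reduction.

We shall also use two standard facts. First, a finite diagram in $\cS_k$ is obtained by extension of scalars from a finite diagram in $\cS_F$, for a finitely generated subfield $F\subseteq k$. For the objects this is a theorem of To\"en \cite{T}, and for the morphisms it holds because the formation of perfect bimodules commutes with filtered colimits of algebras. Secondly, if $\cC$ belongs to $\cS_F$ and $k$ is an extension of $F$, then the natural map
\begin{equation}\label{basechange}
\HP_n(\cC/F)\otimes_Fk\to\HP_n(\cC_k/k)
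\end{equation}
is an isomorphism. Indeed, Hochschild homology commutes with extension of scalars and has finite total dimension, so only finitely many terms of the Tate spectral sequence contribute in each degree.

\begin{proposition}\label{HPproposition}
The diagram obtained by applying $\HP_n(-/\C)$ to a finite diagram in $\cS_\C$ is $p$-adically rational at all embeddings.
\end{proposition}
\begin{proof}
Descend the diagram to a finite diagram $\cD$ in $\cS_F$, with $F\subset\C$ finitely generated. By (\ref{basechange}), $H_F=\HP_n(\cD/F)$ is an $F$-form of the diagram in question. Given $\iota\co F\to\overline{\Q}_p$, extend scalars along $\iota$ to get a finite diagram $\cD_\iota$ in $\cS_{K_\iota}$, and put $T_\iota=T_n(\cD_\iota)$. Theorem~\ref{Matsumototheorem} and (\ref{basechange}) show that the two diagrams over $K_\iota$ in (\ref{localiso}) become isomorphic over $B_{\dR}$. By Lemma~\ref{NDlemma} they are isomorphic.
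\end{proof}

\subsection{The proofs of Theorems \ref{formtheorem} and \ref{polynomialtheorem}}
The category $\cS_k$ is essentially small, so Proposition~\ref{compactnessproposition} applies to it. The only remaining point is that there may be infinitely many functors between two given objects.

\medskip
\noindent\textit{Proof of Theorem \ref{formtheorem}.}
Let $H$ be one of the functors in the theorem and let $E$ be the number field over which we seek a form. In the second statement of (iii) we assume that $H$ has an $\R$-form; the converse implication is clear.

The restriction of $H$ to any finite diagram has an $E$-form. In cases (i) and (iii) this follows directly from Proposition~\ref{HPproposition} and Theorem~\ref{finitetheorem}. In case (ii) the complexified diagram has an $\R$-form by (\ref{basechange}), hence a $\Q$-form $L$, and $L\otimes\R$ is isomorphic to the original real diagram by Lemma~\ref{NDlemma}.

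Now let $A$ be a finite set of objects and let $r$ be the dimension of $\bigoplus_{X\in A}H(X)$. Let $\Lambda$ be the $\Q$-vector space spanned by the maps $H(\Phi)$, where $\Phi$ runs through all functors between objects of $A$. Any finite collection of these maps preserves an $E$-form, and so spans a $\Q$-vector space of dimension at most $[E:\Q]\,r^2$. Thus $\Lambda$ is finite dimensional. Choose finitely many functors whose induced maps span $\Lambda$. An $E$-form of the resulting finite diagram is preserved by all of $\Lambda$, and is therefore an $E$-form of $H|_A$.

Proposition~\ref{compactnessproposition} now shows that $H$ has an $E$-form and that this is unique up to natural isomorphism. Its restriction to a finite diagram contains a lattice by Theorem~\ref{finitetheorem}(iv).\qed

\medskip
\noindent\textit{Proof of Theorem \ref{polynomialtheorem}.}
The pair $(\cC,\Phi)$ descends to a finitely generated field, which we may embed in $\C$. By (\ref{basechange}) we may therefore assume that $k=\C$. Let $P$ be the characteristic polynomial of $\Phi$ on $\HP_n(\cC/\C)$. By Theorem~\ref{formtheorem}(iii), $\Phi$ preserves a $\Z$-lattice in a $\Q$-form of the sum of two copies of this space, so that $P^2\in\Z[t]$. Every automorphism of $\C$ fixes $P^2$ and hence also its unique monic square root $P$. Thus $P\in\Q[t]$, and $P\in\Z[t]$ by Gauss's lemma.\qed

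\subsection{Consequences}
Fix a number field $E\subset\C$ without real embeddings, and let $L_0$ and $L_1$ be $E$-forms of $\HP_0$ and $\HP_1$ on $\cS_\C$. After multiplying $L_0$ by a scalar, we may assume that $L_0(\Perf(\C))$ contains the unit $1\in\HP_0(\C/\C)$.

\begin{corollary}\label{propertiescorollary}
The functors $L_n$ have the following properties.
\begin{enumerate}
\item[(i)] $L_0(\cC)$ contains the Chern character of every object of $\cC$.
\item[(ii)] There are natural isomorphisms
\[
L_n(\cC\otimes\cD)\cong\bigoplus_{a+b\equiv n\bmod 2}L_a(\cC)\otimes_EL_b(\cD).
\]
\item[(iii)] On the full subcategory of $\cS_\C$ where \textup{(\ref{Blancmap})} is an isomorphism, $L_n$ is naturally isomorphic to $\K^{\mathrm{top}}_n\otimes E$. This subcategory contains all smooth projective varieties.
\end{enumerate}
\end{corollary}
\begin{proof}
An object of $\cC$ is the same thing as a functor $\Perf(\C)\to\cC$, and its Chern character is the image of $1$ under the induced map. This gives (i). By the K\"unneth formula for the periodic cyclic homology of smooth and proper categories \cite{MT}, the two sides of (ii) are $E$-forms of the same diagram on $\cS_\C\times\cS_\C$. Similarly, the two functors in (iii) are $E$-forms of the same diagram. In both cases we apply Proposition~\ref{compactnessproposition}(ii).
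\end{proof}

Finally, Theorem~\ref{polynomialtheorem} shows that the symmetries of a smooth and proper category obey the same arithmetic constraints as those of a projective variety.

\begin{corollary}
Let $\cC$ belong to $\cS_\C$ and let $r=\dim\HP_n(\cC/\C)$.
\begin{enumerate}
\item[(i)] An autoequivalence of $\cC$ has determinant $\pm1$ on $\HP_n(\cC/\C)$. If its eigenvalues have absolute value at most one, then they are roots of unity whose orders $m$ satisfy $\varphi(m)\leq r$.
\item[(ii)] If a group of autoequivalences has finite image in $\GL(\HP_n(\cC/\C))$, then the order of this image divides Minkowski's number $\prod_\ell\ell^{e_\ell}$, where $\ell$ runs through the primes and $e_\ell=\sum_{j\geq0}\lfloor r/(\ell^j(\ell-1))\rfloor$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first statement follows by applying Theorem~\ref{polynomialtheorem} to the autoequivalence and its inverse, and then using Kronecker's theorem on algebraic integers. In (ii) the character of the image is rational by Theorem~\ref{polynomialtheorem}. Schur proved that Minkowski's bound holds for all finite subgroups of $\GL_r(\C)$ with rational character; see \cite{Se}.
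\end{proof}

\end{document}
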